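# The perverse Hodge numbers of moduli spaces of twisted Higgs bundles

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $C$ be a smooth projective complex curve of genus $g$, and $L$ a line bundle of positive degree greater than $2g-2$. Let $M$ be the moduli space of stable $L$-twisted Higgs bundles of coprime rank and degree. We determine, in every rank and genus, the Hodge numbers of the graded pieces of the perverse filtration on $H^*(M)$. They are given by the sum over partitions predicted by Chuang, Diaconescu and Pan, in the form written down by Mozgovoy.

## Introduction

Write $\deg L=2g-2+k$, with $k\ge1$ and $\deg L>0$. For coprime $n,d$, let $M$ be the moduli space of stable pairs $(E,\theta:E\to E\otimes L)$ of rank $n$ and degree $d$. It is smooth, and the Hitchin map
$$h:M\to A=\bigoplus_{i=1}^nH^0(C,L^i)$$
is projective [Ni], of relative dimension $\gamma=\gamma_n=(g-1)n^2+k\binom n2+1$. This map endows $H^*(M)$ with a perverse filtration $P_0\subset\dots\subset P_{2\gamma}$ by Hodge substructures. The question is to find the Hodge numbers of $\mathrm{Gr}^P_iH^j(M)$.

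The expected answer is the following. Put
$$\zeta(x)=\frac{\prod_{i=1}^{2g}(1-\alpha_ix)}{(1-x)(1-qx)}.$$
Denote by $a,l$ the arm and leg of a box of a partition, and define $H_n(t)$ by
$$\sum_\lambda T^{|\lambda|}\prod_{\square\in\lambda}(-q^at^{a-l})^k\,t^{(1-g)(2l+1)}\,\zeta(q^at^{a+l+1})
=\mathrm{Exp}\Big(\sum_{n\ge1}\frac{(-1)^{kn}\,t^{1-\gamma_n}H_n(t)}{(1-t)(1-qt)}\,T^n\Big).\tag{1}$$
Let $H_n(t,u,v)$ be the specialisation in which $q=uv$, half of the $\alpha_i$ equal $u$, and the others equal $v$. The prediction is
$$\sum_{i,r,s}(-1)^{r+s}\,h^{r,s}\big(\mathrm{Gr}^P_iH^{r+s}(M)\big)\,t^iu^rv^s=H_n(tuv,u^{-1},v^{-1}).\tag{2}$$
Chuang, Diaconescu and Pan derived the sum over partitions from string theory, as the refined stable pair series of the threefold $\mathrm{Tot}(L\oplus K_CL^{-1})$ [CDP1]. Formula (2) is their refined Gopakumar–Vafa expansion for this threefold [CDP2, §§1, 3]. The normalisation (1) is Mozgovoy's [Moz].

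The value $t=1$, which forgets the filtration, is understood. Schiffmann counted ordinary Higgs bundles over finite fields [Sch], and Mellit reduced his formula to a sum over partitions [Me1]. Mozgovoy–Schiffmann [MoS] and Mozgovoy–O'Gorman [MO] did the same for $k\ge1$.

Less is known about the filtration. Chaudouard and Laumon showed that all summands of $Rh_*\mathbb Q$ have full support [CL]. Maulik and Shen showed that the left side of (2) does not depend on $d$ [MaS]. Monavari computed the $K$-theoretic stable pair series of local curves [Mon]. To our knowledge, the perverse side has not been computed in arbitrary rank and genus. We do not consider $L=K_C$, where the corresponding statement amounts, through $P=W$, to the conjecture of Hausel and Rodriguez-Villegas [HRV]; see [dCHM] for rank two and [SV] for the pure part.

We prove (2) for all $g$, $n$ and $k$ as above (Theorem 12).

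*Counting bundles with a section.* On an integral spectral curve, the perverse filtration is determined by the Hilbert schemes of points, by Maulik–Yun [MY] and Migliorini–Shende [MiS]. We therefore count Higgs bundles with a section over a finite field. There are four steps.

- We count parabolic bundles with a section and a nilpotent endomorphism. Serre duality gives a recursion which turns this count into a sum over partitions of Euler products.
- Two counts on the projective line identify the local factors with Macdonald polynomials.
- A Fourier transform converts the result into a count of Higgs bundles with generic residues. Their spectral curves are integral.
- Springer theory recovers the whole Hitchin fibration, including its non-reduced spectral curves, from these generic slices.

The link between generic residues, stable pairs and Macdonald polynomials was proposed on physical grounds by Chuang, Diaconescu, Donagi and Pantev [CDDP]. Determining local factors from the projective line is an idea of Mellit [Me2], who applies it to a different count. The third step follows Hausel, Letellier and Rodriguez-Villegas [HLV], with non-split orbits as in Letellier's work [Le2].

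## 1. Symmetric functions and parabolic bundles

This section fixes the notation and collects the standard facts needed for the counts.

### Generating series

We put $n(\lambda)=\sum_i(i-1)\lambda_i=\sum_\square l$. The symbols $m_\lambda,e_n,p_\lambda,s_\lambda$ and the scalar product $\langle\ ,\ \rangle$ are those of [Mac]. The Adams operation $\psi_r$ raises each of $T,t,q,\alpha_i$ to the $r$-th power and sends $p_i$ to $p_{ri}$. We put $\mathrm{Exp}=\exp\circ\sum_r\psi_r/r$, with inverse $\mathrm{Log}$.

All series are power series in $T$ whose coefficients are Laurent series in $t$. For a curve over $\mathbb F_q$, we specialise the $\alpha_i$ to the Frobenius eigenvalues on $H^1$, after applying the Adams operations. Then $\zeta$ is the zeta function of the curve.

### Macdonald polynomials

Let $\tilde H_\lambda[X]$ be the modified Macdonald polynomial with parameters $q_1=qt$, $q_2=t^{-1}$. Put
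$$\kappa=\frac1{(q_1-1)(1-q_2)}=\frac t{(1-t)(1-qt)},\qquad B_\lambda=\sum_{(i,j)\in\lambda}q_1^{j-1}q_2^{i-1},$$
$$w_\lambda=\prod_\square(q_1^{a+1}-q_2^l)(q_1^a-q_2^{l+1})=\prod_\square t^{-2l-1}(1-q^at^{a+l+1})(1-q^{a+1}t^{a+l+1}).$$
We use the following facts ([Mac, Ch. VI], [GHT]).

- **(M1)** $\sum_\lambda T^{|\lambda|}\tilde H_\lambda[X]\tilde H_\lambda[Y]/w_\lambda=\mathrm{Exp}(\kappa TXY)$.
- **(M2)** $\tilde H_\lambda[1]=1$ and $\tilde H_\lambda[-1]=\prod_\square(-q^at^{a-l})$. Here $X=\pm1$ means $p_i\mapsto\pm1$ for all $i$.
- **(M3)** $t^{n(\lambda)}\tilde H_\lambda=\sum_\mu K_{\mu\lambda}(qt,t)s_\mu=s_\lambda+O(t)$.
- **(M4)** The operator $D_0F=[z^0]\,F[X-\frac1{\kappa z}]\,\mathrm{Exp}(-zX)$ satisfies $\kappa(D_0-1)\tilde H_\lambda=B_\lambda\tilde H_\lambda$.

For any real $q>0$, the Laurent polynomial $B_\lambda$ in $t$ determines the lengths of the diagonals of $\lambda$. Hence it determines $\lambda$.

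**Lemma 1.** *We have*
$$\sum_\lambda T^{|\lambda|}B_\lambda\frac{\tilde H_\lambda[X]\tilde H_\lambda[Y]}{w_\lambda}=\mathrm{Exp}(\kappa TXY)\cdot\kappa\sum_{n\ge1}T^ne_n[X]e_n[Y].$$

*Proof.* The operator $D_0$ multiplies $\mathrm{Exp}(\kappa TXY)$ by
$$[z^0]\,\mathrm{Exp}(-TY/z-zX)=\sum_{n\ge0}T^ne_n[X]e_n[Y].$$
Apply $\kappa(D_0-1)$ to (M1). ∎

### Parabolic bundles

Until the end of Section 4, $C$ is a smooth projective geometrically connected curve over $\mathbb F_q$. It carries distinct rational points $x_1,\dots,x_k$, and $D=\sum x_j$.

Fix $m\ge1$. A *parabolic bundle* $E$ is a decreasing sequence of vector bundles $(E^r)_{r\in\mathbb Z}$ with $E^{r+m}=E^r(-D)$. Equivalently, it is a bundle $E^0$ with a flag of $m$ steps, possibly repeated, in each fibre $E^0_{x_j}$. Parabolic bundles are the vector bundles on the $m$-th root stack of $(C,D)$ [Bo]. Serre duality on this stack reads
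$$\mathrm{Ext}^1(E,F)^*=\mathrm{Hom}(\tau^{-1}F,E),\qquad(\tau^{-1}F)^r=F^{r-1}\otimes K_C(D)^{-1}.$$
The parabolic bundle $\mathcal O$ has $\mathcal O^0=\mathcal O_C$ and $\mathcal O^1=\dots=\mathcal O^m=\mathcal O_C(-D)$. It satisfies $\mathrm{Hom}(\mathcal O,E)=H^0(E^0)$.

We attach an alphabet $X_j=(X_{j,1},\dots,X_{j,m})$ to $x_j$, and put
$$\mathrm{wt}(E)=T^{\mathrm{rk}E}\,t^{\chi(E^0)}\prod_{j=1}^k\prod_{r=1}^mX_{j,r}^{\dim(E^{r-1}/E^r)_{x_j}}.$$
This weight is multiplicative in short exact sequences.

## 2. Nilpotent pairs with a section

In this section we express a count of bundles with a section as a sum of Euler products (Proposition 3).

A *pair* is a parabolic bundle with a nilpotent endomorphism $N$. We write $\mathrm{Hom}_N$, $\mathrm{Ext}^1_N$ and $\mathrm{Aut}_N$ for morphisms, extensions and automorphisms of pairs. Let $\mathcal P_B$ be the class of pairs $F$ such that all Harder–Narasimhan slopes of $F^0$ are at least $-B$. It is closed under extensions and under targets of generically surjective maps. It has finitely many objects of given rank and degree. Put
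$$\Phi_i=\sum_{F\in\mathcal P_B}\frac{q^{i\,h^0(F^0)}\,\mathrm{wt}(F)}{|\mathrm{Aut}_NF|}\quad(i=0,1),\qquad
\Phi(J)=\sum_{F\in\mathcal P_B}\frac{|\mathrm{Hom}_N(J,F)|\,\mathrm{wt}(F)}{|\mathrm{Aut}_NF|}.$$

### A recursion

**Proposition 2.** *For $J\in\mathcal P_B$,*
$$\Phi(J)=\Phi_0+\sum_{J\to J'}\mathrm{wt}(J')\,\Phi(\tau^{-1}J').$$
*The sum is over the generically surjective maps to nonzero pairs, up to isomorphism of the target.*

*Proof.* A map $J\to F$ factors uniquely through the saturation $J'$ of its image. The map $J\to J'$ has no automorphisms, and $F\in\mathcal P_B$ if and only if $F''=F/J'\in\mathcal P_B$. The zero maps contribute $\Phi_0$.

Fix $J\to J'$ and $F''$. The groupoid of extensions of $F''$ by $J'$ has cardinality $|\mathrm{Ext}^1_N(F'',J')|/|\mathrm{Hom}_N(F'',J')|$. Consider the exact sequence
$$0\to\mathrm{Hom}_N\to\mathrm{Hom}\xrightarrow{[N,\cdot]}\mathrm{Hom}\to\mathrm{Ext}^1_N\to\mathrm{Ext}^1\xrightarrow{[N,\cdot]}\mathrm{Ext}^1,$$
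with all terms evaluated at $(F'',J')$. It shows that this cardinality is the order of the kernel of the last arrow, hence also of its cokernel. By Serre duality, the cokernel is dual to $\mathrm{Hom}_N(\tau^{-1}J',F'')$. Summing over $F''$ with weight $\mathrm{wt}(J')\mathrm{wt}(F'')/|\mathrm{Aut}_NF''|$ gives the result. ∎

### Chains of lattices

Let $O=\mathbb F_q[[\pi]]$ and let $\lambda$ be a partition. Put $R_i=O[N]/N^{\lambda_i}$ and $V_i=R_i[\pi^{-1}]$, with projections $\mathrm{pr}:V_i\to V_{i+1}$. By a lattice we mean an $N$-stable $O$-lattice. We define two local series.

The first is
$$Z_\lambda(q,t)=\sum t^{\sum_i\dim(\Lambda_i/R_i)}=1+O(t),$$
summed over the lattices $\Lambda_i\subset V_i$ with $1\in\Lambda_1$ and $\mathrm{pr}(\Lambda_i)\subset\Lambda_{i+1}$.

The second is
$$G_\lambda(X)=\sum t^{\sum_i\dim(\Lambda^0_i/R_i)}\prod_i\prod_{r=1}^mX_r^{\dim(\Lambda_i^{r-1}/\Lambda_i^r)}.$$
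It is summed over the decreasing sequences of lattices $(\Lambda_i^r)_{r\in\mathbb Z}$ in $V_i$ such that
$$\Lambda_i^{r+m}=\pi\Lambda_i^r,\qquad1\in\Lambda_1^0,\qquad\mathrm{pr}(\Lambda_i^{r-1})\subset\Lambda_{i+1}^r.$$
Put $F_\lambda(X)=t^{-n(\lambda)}G_\lambda(X)/Z_\lambda(q,t)$. This is a homogeneous polynomial of degree $|\lambda|$ in $X_1,\dots,X_m$. We do not yet know that it is symmetric.

**Proposition 3.** *If $B\ge n\,|\deg K_C(D)|$, then $\Phi_1/\Phi_0\equiv\Omega\pmod{T^{n+1}}$, where*
$$\Omega=\sum_\lambda T^{|\lambda|}\,t^{(1-g)(|\lambda|+2n(\lambda))}\prod_{x\in|C|}Z_\lambda(q^{\deg x},t^{\deg x})\prod_{j=1}^kF_\lambda(X_j).$$

*Proof.* Let $J_0=\mathcal O[N]/N^n$. For $F$ of rank at most $n$ we have $\mathrm{Hom}_N(J_0,F)=H^0(F^0)$, so $\Phi_1\equiv\Phi(J_0)$. The bound on $B$ allows us to iterate Proposition 2 up to order $T^n$. We obtain $\Phi_1/\Phi_0\equiv\sum\prod_i\mathrm{wt}(J_i)$, summed over the finite sequences of generically surjective maps
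$$J_0\to J_1,\qquad\tau^{-1}J_1\to J_2,\qquad\tau^{-1}J_2\to J_3,\quad\dots$$
The ranks $\lambda_i$ of the $J_i$ form a partition.

Put $\Lambda_i^r=J_i^r\otimes K_C(D)^{i-1}$. The image of $1\in J_0$ identifies the generic fibre of $\Lambda_i^r$ with $\mathbb F_q(C)[N]/N^{\lambda_i}$. The maps become the projections $\Lambda_i^{r-1}\to\Lambda_{i+1}^r$. Thus a sequence of type $\lambda$ amounts to a chain of lattices at each closed point, equal to $(R_i)$ almost everywhere. These chains are counted by $Z_\lambda$ outside $D$ and by $G_\lambda$ on $D$.

Finally, $\chi(J_i^0)$ is the sum of the local lengths $\dim_{\mathbb F_q}(\Lambda_i^0/R_i)$ and of
$$\lambda_i\big(1-g-(i-1)(2g-2+k)\big).$$
These last terms add up to $(1-g)(|\lambda|+2n(\lambda))-k\,n(\lambda)$. ∎

**Lemma 4.** *We have $F_\lambda(1,0,\dots,0)=1$ and $t^{n(\lambda)}F_\lambda=s_\lambda(X_1,\dots,X_m)+O(t)$.*

*Proof.* The chains contributing to $G_\lambda(1,0,\dots,0)$ have $\Lambda_i^1=\pi\Lambda_i^0$. The conditions on them say exactly that $(\pi^{i-1}\Lambda_i^0)$ is a chain counted by $Z_\lambda$. Hence $G_\lambda(1,0,\dots,0)=t^{n(\lambda)}Z_\lambda$.

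The constant term of $G_\lambda$ counts the chains with $\Lambda_i^0=R_i$. For these, $\Lambda_i^r=(\pi,N^{\nu_i^r})$ with $0=\nu_i^0\le\dots\le\nu_i^m=\lambda_i$. The remaining conditions are $\nu_{i+1}^r\le\nu_i^{r-1}$. They say that each $\nu^r/\nu^{r-1}$ is a horizontal strip. So these chains are the semistandard tableaux of shape $\lambda$. ∎

## 3. Computation of the local factors

The series $Z_\lambda$ and $F_\lambda$ do not depend on the curve. We determine them by computing $\Omega$ directly on $\mathbb P^1$.

### The projective line

**Proposition 5.** *Take $C=\mathbb P^1$, with marked points $0,\infty,1$ and alphabets $X$, $Y$, $(1,z,0,\dots,0)$. Then*
$$\Omega\equiv\mathrm{Exp}(\kappa TXY)\Big(1+z\,\kappa\sum_{n\ge1}T^ne_n[X]e_n[Y]\Big)\pmod{z^2}.$$

*Proof.* For an indecomposable parabolic bundle $I$, let $q_I$ be the order of the residue field of $\mathrm{End}\,I$. If $E=\bigoplus I^{r_I}$, the number of nilpotent endomorphisms of $E$ divided by $|\mathrm{Aut}E|$ is $\prod_Iq_I^{r_I^2-r_I}/|GL_{r_I}(\mathbb F_{q_I})|$. Euler's identity reads
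$$\sum_{r\ge0}\frac{Q^{r^2-r}x^r}{|GL_r(\mathbb F_Q)|}=\exp\sum_{s\ge1}\frac{x^s}{s(Q^s-1)}.$$
Letting $B\to\infty$, we get
$$\log\Omega=\sum_I\sum_{s\ge1}\frac{q^{s\,h^0(I^0)}-1}{s\,(q_I^s-1)}\,\mathrm{wt}(I)^s.\tag{3}$$

*The terms without $z$.* They come from parabolic bundles with the two marked points $0,\infty$. By the Birkhoff decomposition, these are sums of line bundles. The line bundles are the $L(b,c)$, for $(b,c)\in\mathbb Z^2/\mathbb Z(m,-m)$, where
$$L(b,c)^r=\mathcal O\big(\lfloor\tfrac{b-r}m\rfloor\,[0]+\lfloor\tfrac{c-r}m\rfloor\,[\infty]\big).$$
There is one of them for each choice of $b\bmod m$, $c\bmod m$ and $\chi\in\mathbb Z$, and it has $h^0=\max(\chi,0)$. Since $\sum_{\chi\ge0}\frac{q^\chi-1}{q-1}t^\chi=\kappa$, they contribute $\mathrm{Exp}(\kappa TXY)$ to $\Omega$.

*The terms linear in $z$.* They come from indecomposable objects made of a sum $L_1\oplus\dots\oplus L_n$ of such line bundles and a line in the fibre at $1$. The space $\mathrm{Hom}(L(b,c),L(b',c'))$ has a basis of monomials, indexed by the representatives of $(b'-b,c'-c)$ in $\mathbb N^2$. These monomials do not vanish at $1$.

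If the line has a zero coordinate, the object decomposes. If $\mathrm{Hom}(L_i,L_j)\ne0$ for some $i\ne j$, an automorphism produces a zero coordinate. If there are no such maps, the endomorphism ring of the sum is $\mathbb F_q^n$. All lines with nonzero coordinates are then equivalent, and give one indecomposable object with $q_I=q$.

So the indecomposables of rank $n$ correspond to the antichains of $\mathbb Z^2$ which consist of $n$ orbits under translation by $(m,-m)$. Such an antichain is the graph of a decreasing bijection between two $m$-periodic subsets of $\mathbb Z$, each made of $n$ residue classes. The choice of these subsets contributes $e_n[X]e_n[Y]$.

Enumerate the subsets increasingly as $(b_i)$ and $(c_i)$, with $b_0,c_0$ their least nonnegative elements. The antichains are the sets $\{(b_i,c_{\chi-1-i})\}_{i\in\mathbb Z}$, for $\chi\in\mathbb Z$. Now $h^0$ is the number of points with both coordinates nonnegative, and $h^1$ is the number with both negative. Hence $h^0=\max(\chi,0)$ and $h^1=\max(-\chi,0)$. The sum over $\chi$ in (3) is again $\kappa$. ∎

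### An arbitrary curve

**Theorem 6.** *For $m\ge\max(|\lambda|,2)$ we have $F_\lambda=\tilde H_\lambda$. Moreover $Z_\lambda=\prod_\square(1-q^at^{a+l+1})^{-1}$. Hence, letting $m\to\infty$, we have for every $(C,D)$*
$$\Omega=\sum_\lambda T^{|\lambda|}\prod_{\square\in\lambda}t^{(1-g)(2l+1)}\zeta(q^at^{a+l+1})\prod_{j=1}^k\tilde H_\lambda[X_j].\tag{4}$$

*Proof.* Put $u_\lambda=t^{|\lambda|+2n(\lambda)}\prod_{x\in|\mathbb P^1|}Z_\lambda(q^{\deg x},t^{\deg x})$. By Lemma 4, we can write $F_\lambda(1,z,0,\dots,0)=1+\beta_\lambda z+O(z^2)$. Compare Propositions 3 and 5 with (M1) and Lemma 1. Summing over the partitions of a fixed $n\le m$, we get
$$\sum u_\lambda F_\lambda\otimes F_\lambda=\sum w_\lambda^{-1}\tilde H_\lambda\otimes\tilde H_\lambda,\qquad
\sum u_\lambda\beta_\lambda F_\lambda\otimes F_\lambda=\sum w_\lambda^{-1}B_\lambda\tilde H_\lambda\otimes\tilde H_\lambda.$$

Let $S_n$ be the space of symmetric polynomials of degree $n$ over $\mathbb Q((t))$. By (M3), the $\tilde H_\lambda$ form a basis of $S_n$. The first identity shows that the span of the $F_\lambda$ contains $S_n$. Since there are $\dim S_n$ of them, the $F_\lambda$ also form a basis of $S_n$.

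View the two tensors as maps $S_n^*\to S_n$, and compose the second with the inverse of the first. The resulting operator is diagonal in both bases, and its eigenvalues $B_\lambda$ are distinct. Thus each $F_\lambda$ is proportional to some $\tilde H_\mu$. By Lemma 4, (M3) and (M2), we have $\mu=\lambda$ and $F_\lambda=\tilde H_\lambda$. It follows that $u_\lambda=w_\lambda^{-1}$.

Put $Y_\lambda(q,t)=Z_\lambda(q,t)\prod_\square(1-q^at^{a+l+1})$. The equality $u_\lambda w_\lambda=1$ says that
$$\prod_{x\in|\mathbb P^1|}Y_\lambda(q^{\deg x},t^{\deg x})=1$$
for every prime power $q$. Suppose that some $Y_\lambda(q,t)$ equals $1+ct^r+\cdots$ with $c\ne0$, and choose $r\ge1$ minimal over all $q$. The product is then $1+(q+1)ct^r+\cdots$, a contradiction. ∎

## 4. Higgs bundles with generic residues

We now pass from endomorphisms to Higgs fields with values in $L=K_C(D)$, where $k\ge1$ and $\deg L>0$. The characteristic is supposed large with respect to $n$. Define $\mathbb A_n$ by $\mathrm{Log}\,\Omega=\sum_n\mathbb A_nT^n$, using the right side of (4).

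Let $\xi$ be a $k$-tuple of monic polynomials of degree $n$ over $\mathbb F_q$ whose $kn$ roots have sum zero. We call $\xi$ *generic* if

- each polynomial has distinct roots, and
- for $0<n'<n$, no choice of $n'$ roots of each polynomial has sum zero.

The degrees of the irreducible factors of the $j$-th polynomial form a partition $\rho_j$. Put $p_\rho=\prod_jp_{\rho_j}[X_j]$. Let $\varepsilon(\rho)$ be the sign of an element of $W=\mathfrak S_n^k$ of cycle type $\rho=(\rho_j)$. Put
$$U_\xi=\sum_{(E,\theta)}\frac{(q^{h^0(E)}-1)\,t^{\chi(E)}}{|\mathrm{Aut}(E,\theta)|},$$
summed over the Higgs bundles of rank $n$ whose residues have characteristic polynomials $\xi$.

**Proposition 7.** *If $\xi$ is generic, then $U_\xi=\varepsilon(\rho)\,q^\gamma\,\langle\mathbb A_n,p_\rho\rangle$.*

We first recall the Fourier transform of a regular semisimple orbit. Fix a nontrivial additive character $\eta$ of $\mathbb F_q$. For a nilpotent endomorphism $N$ of a vector space over a finite field, put
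$$\mathrm{fl}(N)=\sum_\mu\#\{N\text{-stable flags of type }\mu\}\,m_\mu.$$
The numbers $\langle\mathrm{fl}(N),p_\nu\rangle$ are the values of the Green polynomials [Mac, III.7].

Introduce an alphabet $X^f$ for each monic irreducible $f\in\mathbb F_q[x]$. For an arbitrary endomorphism $N$, its $f$-primary part defines a nilpotent endomorphism $N_f$ over $\mathbb F_q[x]/f$. Put $\mathrm{ch}(N)=\prod_f\mathrm{fl}(N_f)[X^f]$.

Let $\mathcal C\subset\mathfrak{gl}_n(\mathbb F_q)$ be the conjugacy class of a regular element $(\xi_i)$ of the Cartan subalgebra $\prod_i\mathbb F_{q^{\nu_i}}$. The theorem of Springer and Kazhdan expresses the Fourier transform of $\mathcal C$ by Deligne–Lusztig induction (see [Le1] and [HLV, §2.5]). Written out with Green polynomials, it is
$$\sum_{y\in\mathcal C}\eta(\mathrm{tr}\,yN)=\varepsilon(\nu)\,q^{\binom n2}\sum_{c\in\prod\mathbb F_{q^{\nu_i}}}\eta\Big(\sum_i\mathrm{Tr}\,\xi_ic_i\Big)\Big\langle\mathrm{ch}(N),\prod_ip_{\nu_i/\deg f_i}[X^{f_i}]\Big\rangle.\tag{5}$$
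Here $f_i$ is the minimal polynomial of $c_i$, and $\mathrm{Tr}$ is the trace from $\mathbb F_{q^{\nu_i}}$ to $\mathbb F_q$.

*Proof of Proposition 7.* By genericity and the residue theorem, the Higgs bundles counted by $U_\xi$ have no proper nonzero invariant subbundle. So consecutive Harder–Narasimhan slopes of $E$ differ by at most $\deg L$. If $h^0(E)\neq0$, all slopes are therefore at least $-B$, where $B=n\deg L$. We restrict all sums to such bundles.

*The Fourier transform.* There is an exact sequence
$$0\to H^0(\mathcal{E}nd\,E\otimes K_C)\to H^0(\mathcal{E}nd\,E\otimes L)\to\bigoplus_j\mathrm{End}(E_{x_j})\to(\mathrm{End}\,E)^*.$$
With Riemann–Roch, it shows that the number of $\theta$ with given residues $(y_j)$ is
$$q^{(g-1)n^2}\sum_{N\in\mathrm{End}E}\eta\Big(\sum_j\mathrm{tr}\,y_jN_{x_j}\Big).$$
For $i=0,1$, put
$$\mathcal Z_i=\sum_{(E,N)}\frac{q^{i\,h^0(E)}\,T^{\mathrm{rk}E}\,t^{\chi(E)}}{|\mathrm{Aut}(E,N)|}\prod_j\mathrm{ch}(N_{x_j}),$$
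where $N$ is any endomorphism and the $j$-th factor uses alphabets $X_j^f$.

Let $I$ index the irreducible factors of all $k$ polynomials. The factor $i\in I$ belongs to the point $x_{j(i)}$, has degree $\nu_i$, and has a root $\xi_i\in\mathbb F_{q^{\nu_i}}$. For $I'\subset I$, define the linear form
$$\mathcal F_{I'}(G)=\sum_{(c_i)_{i\in I'}}\eta\Big(\sum_{i\in I'}\mathrm{Tr}\,\xi_ic_i\Big)\Big\langle G,\prod_{i\in I'}p_{\nu_i/\deg f_i}[X_{j(i)}^{f_i}]\Big\rangle.$$
By (5),
$$U_\xi=\varepsilon(\rho)\,q^{\gamma-1}\,\mathcal F_I\big([T^n](\mathcal Z_1-\mathcal Z_0)\big).\tag{6}$$

*Products do not contribute.* The group $\mathbb F_q$ permutes the polynomials $f$ by translating their roots. The substitution $N\mapsto N+b$ shows that the $\mathcal Z_i$ are invariant.

Let $G',G''$ be invariant, and homogeneous of degrees $n'$ and $n-n'$ at every marked point, with $0<n'<n$. Here $p_r[X^f]$ has degree $r\deg f$. Power sums are primitive, so
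$$\mathcal F_I(G'G'')=\sum_{I'}\mathcal F_{I'}(G')\,\mathcal F_{I\setminus I'}(G''),$$
where $I'$ has total degree $n'$ at every point. Replacing each $c_i$ by $c_i+b$ gives
$$\mathcal F_{I'}(G')=\eta\Big(b\sum_{i\in I'}\mathrm{Tr}\,\xi_i\Big)\mathcal F_{I'}(G').$$
The sum of traces is nonzero by genericity, so $\mathcal F_{I'}(G')=0$. We may therefore replace $\mathcal Z_1-\mathcal Z_0$ by $\log(\mathcal Z_1/\mathcal Z_0)$ in (6).

*The logarithm.* A bundle with an $f$-primary endomorphism is the same as a bundle with a nilpotent endomorphism on $C\otimes\mathbb F_{q^\delta}$, where $\delta=\deg f$. The factors $\mathrm{fl}$ count its invariant parabolic structures. By Proposition 3, modulo $T^{n+1}$, the series $\mathcal Z_1/\mathcal Z_0$ is thus the product over $f$ of the series $\Omega$ of $C\otimes\mathbb F_{q^\delta}$, evaluated at $T^\delta,t^\delta,X_j^f$.

By Theorem 6, $[T^n]\log(\mathcal Z_1/\mathcal Z_0)$ is then a sum over $f$ and over $s\ge1$ such that $r=s\delta$ divides $n$. The term $(f,s)$ is obtained from $\frac1s\mathbb A_{n/r}$ by applying $\psi_r$ to the coefficients and substituting $p_b[X_j]\mapsto p_{sb}[X_j^f]$. Its image under $\mathcal F_I$ vanishes unless $r$ divides every $\nu_i$. In that case the image is
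$$s^{|I|-1}\,\psi_r\langle\mathbb A_{n/r},p_{\rho/r}\rangle\sum_{(c_i):\,f(c_i)=0}\eta\Big(\sum_i\mathrm{Tr}\,\xi_ic_i\Big).$$

Let $\Gamma=\mathrm{Gal}(\mathbb F_{q^r}/\mathbb F_q)$. Each tuple $(c_i)$ of roots of $f$ can be written as $(\sigma_ic)$, with $c\in\mathbb F_{q^r}$ and $\sigma\in\Gamma^I$, in exactly $\delta s^{|I|}$ ways. For fixed $r$, the total coefficient of $\psi_r\langle\mathbb A_{n/r},p_{\rho/r}\rangle$ is therefore
$$\frac1r\sum_{\sigma\in\Gamma^I}\sum_{c\in\mathbb F_{q^r}}\eta\Big(\sum_i\mathrm{Tr}\,\xi_i\sigma_i(c)\Big)
=\frac{q^r}r\,\#\Big\{\sigma:\sum_i\sigma_i^{-1}\mathrm{Tr}_{\mathbb F_{q^{\nu_i}}/\mathbb F_{q^r}}\xi_i=0\Big\}.$$
The last sum consists of $n/r$ roots of each polynomial. It is nonzero if $r>1$, and zero if $r=1$. Only the term $q\langle\mathbb A_n,p_\rho\rangle$ remains. ∎

## 5. The perverse filtration

We return to the moduli space $M$ over $\mathbb C$ and prove (2). By the decomposition theorem [BBD],
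$$Rh_*\mathbb Q\simeq\bigoplus_iK_i[-i],\qquad K_i[\dim A]\text{ perverse},$$
and $\mathrm{Gr}^P_iH^{i+j}(M)=H^j(A,K_i)$. Riemann–Roch gives $\dim A=\gamma+kn-1$.

The group $\mathbb G_m$ scales $\theta$ and contracts $A$. Hence $H^j(M)$ is also the cohomology of the projective fibre $h^{-1}(0)$, and it is pure of weight $j$.

### Variation in families

The next lemma is the usual compactification argument, going back to Simpson [Si].

**Lemma 8.** *Let $S$ be a smooth variety with a $\mathbb G_m$-action which extends to the monoid $\mathbb A^1$. Let $V$ be a representation with positive weights. Let $(v,f):Y\to V\times S$ be proper and equivariant, with $f$ smooth. Then the sheaves $R^jf_!\mathbb Q$ are locally constant.*

*Proof.* Consider
$$Y'=\{(y,s,z)\in Y\times S\times\mathbb A^1:\ f(y)=z\cdot s,\ (v(y),z)\ne0\}.$$
It is smooth over $S\times\mathbb A^1$. Let $\mathbb G_m$ act on $y$ and $z$ only. The orbifold $[Y'/\mathbb G_m]$ is proper over the product of $S$ with a weighted projective stack. Hence it is smooth and proper over $S$. The divisor $z=0$ is smooth over $S$, and its complement is $Y$. The result follows from Ehresmann's theorem. ∎

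**Corollary 9.** *For fixed $n$ and $d$, the Hodge numbers of $H^j(A,K_i)$ depend only on $g$ and $k$.*

*Proof.* Take a family of pairs $(C,L)$ over a smooth base $S$ with trivial action. The relative complexes $K_i$ are locally acyclic over $S$, being summands of a proper direct image from a variety smooth over $S$. So they restrict to the complexes $K_i$ of the fibres.

Locally on $S$, Lemma 8 applies to the relative moduli space. It shows that the perverse filtration on $H^*_c(M)$ is a filtration by local systems. It consists of Hodge substructures in each fibre [dCM], so the Hodge numbers of its graded pieces are locally constant. We conclude by Poincaré duality, since the moduli stack of pairs $(C,L)$ is connected. ∎

From now on we take $L=K_C(D)$, with $C$ and the distinct points $x_1,\dots,x_k$ defined over a number field.

### The Weyl group action

Let $\mathfrak g\subset\mathfrak{gl}_n^k$ be the hyperplane where the sum of the traces vanishes. Let $\mathfrak t\subset\mathfrak g$ be its diagonal part, of dimension $kn-1$, and let $\omega:\mathfrak t\to\mathfrak c=\mathfrak t/W$ be the quotient map. The characteristic polynomials of the residues define $\pi:A\to\mathfrak c$.

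**Proposition 10.** *There are representations $V_i^j$ of $W$ such that $R^j\pi_!K_i=(\omega_*\underline V_i^j)^W$, where $\underline V_i^j$ is the constant sheaf on $\mathfrak t$.*

*Proof.* Consider stable Higgs bundles trivialised along $D$, and their residue map to $\mathfrak{gl}_n^k$. The cokernel of its differential embeds in
$$\mathbb H^2\big(\mathcal{E}nd\,E(-D)\xrightarrow{[\theta,\cdot]}\mathcal{E}nd\,E\otimes K_C\big).$$
This space is dual to $\mathrm{End}(E,\theta)=\mathbb C$. Since the residues lie in the hyperplane $\mathfrak g$, the residue map to $\mathfrak g$ is smooth.

Let $\tilde M$ parametrise the points of $M$ together with a complete flag at each $x_j$, stable under the residue. Locally in the smooth topology, $\tilde M\to M$ is a base change of the Grothendieck–Springer map $\tilde{\mathfrak g}\to\mathfrak g$. Hence $\tilde M\to\mathfrak t$ is smooth, and $\tilde M\to M\times_{\mathfrak c}\mathfrak t$ is a small resolution. The direct image of $\mathbb Q$ under this resolution is the intersection complex. It is $W$-equivariant, and the invariant part of its direct image to $M$ is $\mathbb Q_M$.

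Define $\tilde K_i$ for the map $\tilde M\to A\times_{\mathfrak c}\mathfrak t$ as we defined $K_i$ for $h$. These complexes are $W$-equivariant. Finite direct images preserve perversity, so $K_i$ is the invariant part of the direct image of $\tilde K_i$ to $A$. If $\tilde\pi$ denotes the projection to $\mathfrak t$, we get
$$R^j\pi_!K_i=(\omega_*R^j\tilde\pi_!\tilde K_i)^W.$$
Lemma 8 applies to $\tilde M\to A\times\mathfrak t$. By the decomposition theorem, $R^j\tilde\pi_!\tilde K_i$ is therefore a summand of a local system on the vector space $\mathfrak t$. So it is constant. ∎

### Traces of Frobenius

We now use $\ell$-adic coefficients. The sheaves above are defined over the number field, and Proposition 10 specialises to almost all residue fields $\mathbb F_q$ [BBD, §6]. The Frobenius $\mathrm{Fr}$ acts on $V_i^j$ and commutes with $W$.

We need one more result. Consider a family of integral locally planar curves over a smooth base, whose relative compactified Jacobian has smooth total space. Then the direct images of $\mathbb Q$ from the compactified Jacobian and from all relative Hilbert schemes have only summands of full support ([MiS, Theorem 1 and Corollary 2]; see also [MY]).

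This applies to the spectral curves $C_a$, of arithmetic genus $\gamma$, over the open part of $A$ where they are integral. Indeed, $M$ is there a relative compactified Jacobian [BNR]. The property persists at almost all primes, since the Hilbert schemes of large length are projective bundles over compactified Jacobians. Thus Macdonald's formula for the symmetric powers of smooth curves extends by intermediate extension. For $a\in A(\mathbb F_q)$ with $C_a$ geometrically integral, it gives
$$\sum_{e\ge0}\#C_a^{[e]}(\mathbb F_q)\,t^e=\frac{\sum_i(-t)^i\,\mathrm{Tr}(\mathrm{Fr},(K_i)_a)}{(1-t)(1-qt)}.\tag{7}$$

**Proposition 11.** *At almost all primes,*
$$\sum_{i,j}(-1)^{i+j}\,t^i\,\mathrm{Tr}\big(\mathrm{Fr},H^j_c(A,K_i)\big)=q^{\dim A}H_n(t).$$

*Proof.* Let $w\in W$ have cycle type $\rho$. The form of $\mathfrak t$ twisted by $w$ is an affine space. Its non-generic points lie on a bounded number of geometric hyperplanes. So for large $q$ there is a generic $\xi\in\mathfrak c(\mathbb F_q)$ of type $\rho$.

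All spectral curves over $\pi^{-1}(\xi)$ are geometrically integral. Indeed, a proper monic factor of the characteristic polynomial would have as trace a section of $K_C(D)$ whose residues do not add up to zero.

On such a curve, $Z\mapsto(I_Z^\vee,1)$ identifies the subschemes of length $e$ with the torsion-free sheaves of rank one and Euler characteristic $e+1-\gamma$, equipped with a nonzero section up to scalars. By the spectral correspondence, the left side of (7), summed over $a\in\pi^{-1}(\xi)(\mathbb F_q)$, is $t^{\gamma-1}U_\xi$. The trace formula and Propositions 7 and 10 give
$$\sum_{i,j}(-1)^{i+j}t^i\,\mathrm{Tr}(w\,\mathrm{Fr},V_i^j)=q^\gamma t^{\gamma-1}(1-t)(1-qt)\,\varepsilon(\rho)\langle\mathbb A_n,p_\rho\rangle.$$

Average over $w\in W$. On the left, $V_i^j$ is replaced by $(V_i^j)^W$. On the right, the average of $\varepsilon(\rho)p_\rho$ is $\prod_je_n[X_j]$, and
$$\Big\langle\mathbb A_n,\prod_je_n[X_j]\Big\rangle=(-1)^{kn}\mathbb A_n[-1,\dots,-1].$$
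The substitution $X_j=-1$ commutes with $\mathrm{Log}$. By (M2), it turns (4) into the left side of (1). The averaged right side is therefore $q^\gamma H_n(t)$.

Finally, Proposition 10 gives
$$H_c^{j+2(kn-1)}(A,K_i)=(V_i^j)^W(1-kn),$$
and $\gamma+kn-1=\dim A$. ∎

### Hodge numbers

**Theorem 12.** *Let $C$ be a smooth projective complex curve of genus $g$. Let $L$ be a line bundle of degree $2g-2+k>0$ with $k\ge1$, and let $n,d$ be coprime. Then*
$$\sum_{i,r,s}(-1)^{r+s}\,h^{r,s}\big(\mathrm{Gr}^P_iH^{r+s}(M)\big)\,t^iu^rv^s=H_n(tuv,u^{-1},v^{-1}).$$

*Proof.* By Corollary 9, we may keep the choice of $(C,L)$ made above. Poincaré duality and the relative hard Lefschetz theorem give
$$H^j_c(A,K_i)^*\simeq H^{2\dim A-j}(A,K_i)(\dim A+i).\tag{8}$$

Each coefficient of $H_n(t)$ is a polynomial in $q$ and the $\alpha_i$, symmetric in the $\alpha_i$. It is thus the trace of Frobenius on a virtual Galois representation $\mathcal H_i$, built from $\mathbb Q_\ell(-1)$ and the exterior powers of $H^1(C)$. By Chebotarev's theorem, Proposition 11 is an equality of virtual Galois representations. Dualising it and using (8), we find
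$$\sum_j(-1)^j\big[\mathrm{Gr}^P_iH^j(M)\big]=\mathcal H_i^*(-i).\tag{9}$$

The steps of the perverse filtration are the kernels of the restriction maps to the preimages of a general flag of affine subspaces of $A$ [dCM]. We may take this flag over the number field. The comparison theorem of $p$-adic Hodge theory is functorial for arbitrary varieties [Be]. It therefore identifies the Hodge–Tate numbers of $\mathrm{Gr}^P_iH^j(M)$ with the dimensions of the graded pieces of its Hodge filtration. By purity, the Frobenius weights in (9) separate the degrees $j$.

So the two sides of (9) have the same Hodge polynomial. That of the right side is the coefficient of $t^i$ in $H_n(tuv,u^{-1},v^{-1})$. ∎

The following positivity was observed by Mozgovoy in computer tests [Moz, §3.4].

**Corollary 13.** *Under the same assumptions on $g$ and $k$, $H_n(t,-u,-v)$ is a polynomial with nonnegative integer coefficients.*

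*Proof.* Its coefficient of $t^iu^{i-r}v^{i-s}$ is $h^{r,s}(\mathrm{Gr}^P_iH^{r+s}(M))$. ∎

**Remark 14.** For $g\ge2$ and $L$ effective, Maulik and Shen proved that the intersection cohomology of the moduli space of semistable Higgs bundles, with its perverse and Hodge filtrations, is independent of $d$ [MaS]. In that case Theorem 12 holds for every $d$, with $IH^*$ in place of $H^*$.

## 6. An example

We make the formula explicit in rank two, where $\gamma=4g-3+k$. The coefficient of $T^2$ in the logarithm of (1) involves the partitions $(1)$, $(2)$ and $(1,1)$. Using $\psi_2\zeta(t)=\zeta(t)\zeta(-t)$, we obtain
$$\frac{H_2(t)}{\prod_i(1-\alpha_it)}=\zeta(t^2)+q^kt^{2g-2+2k}\zeta(qt^2)-\tfrac12\,t^{2g-2+k}\big(\zeta(t)+(-1)^k\zeta(-t)\big).$$

Take $g=1$ and $\deg L=2$. The right side specialises to $1+(uv-u-v)t^2+u^2v^2t^4$. The polynomial of Theorem 12 is then
$$(1-tu)(1-tv)\big(1+t^2\,uv(1-u-v)+t^4u^2v^2\big).$$

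This can be compared with the fixed locus of $\mathbb G_m$ on $M$, which has two components. One is the moduli space of stable bundles, isomorphic to $C$, of Morse index $0$. The other is isomorphic to $C\times C$ and has index $2$. The Poincaré polynomial of $M$ is thus $(1+x)^2+x^2(1+x)^4$, which is the value of the polynomial above at $t=1$, $u=v=-x$.
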